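# A growth alternative and uniform boundedness for correspondences on curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of images of a generic point under iteration of an algebraic correspondence on a complex curve grows either exponentially or like $n^r$ for an integer $r$. We classify the correspondences of the second kind. We also prove that finite orbits are uniformly bounded, apart from a factor coming from a curve of genus at most one. Over number fields this bounds the degree of a minimal first integral. In particular, it is decidable whether two rational functions have a common composite.

## 1. Introduction

Let $X$ be a smooth irreducible projective complex curve. A *correspondence* on $X$ is a reduced curve $\Gamma\subset X\times X$, possibly reducible, with no horizontal or vertical component. Let $b(n)$ be the number of distinct points reachable from a generic point in at most $n$ forward steps.

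Since $b$ is submultiplicative, either $b(n)\ge\lambda^n$ for some $\lambda>1$, or $b(n)=e^{o(n)}$. Full orbits, in which backward steps are allowed, are covered by replacing $\Gamma$ with its union with its transpose.

### Previous results

Veselov [Ve] proposed polynomial growth of $b$ as the mark of integrability. The following was known.

* **Graphs of maps.** If $\Gamma$ is a union of graphs of endomorphisms, its growth is polynomial or exponential, by Bell, Huang, Peng and Tucker [BHPT]. Beaumont [Be] gave a uniform version.
* **Multivalued correspondences.** Families with polynomial growth are known [Ve, Ch, PS]. Piene and Shapiro [PS] leave the classification open even for full orbits in bidegree $(2,2)$.
* **Finite orbits.** The orbits are finite exactly when there is a *first integral*, a nonconstant function constant on orbits (Bellaïche [Bl]; see also [PS]). The effective test in [PS] needs a bound on the orbit size as input.
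* **Deciding finiteness.** Common composites of polynomials in characteristic zero are classified (Ritt; see [BWZ]). For rational functions, the absence of an evident algorithm is noted in [Int]. For orbits of lattice walks with large steps, only a semi-algorithm was available [BBM, BH].

### New results

Let $\mathbb G$ be $\mathbb G_a$, $\mathbb G_m$ or an elliptic curve, written additively, and let $\overline{\mathbb G}$ be its smooth completion. Let $\Sigma$ be a finite group of group automorphisms of $\mathbb G$, with quotient map $q:\overline{\mathbb G}\to\overline{\mathbb G}/\Sigma$. Consider three kinds of *model* correspondence on a curve $Y$.

* **(I) Iteration.** $Y=\mathbb P^1$, with steps $w\mapsto f^k(w)$ for $0\le k\le m$, where $f$ is one nonconstant rational map.
* **(T) Translation.** $Y=\overline{\mathbb G}/\Sigma$, with steps $q(z)\mapsto q(z+c)$ for finitely many $c\in\mathbb G$.
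* **(M) Multiplication.** $Y=\overline{\mathbb G}/\Sigma$, with steps $q(z)\mapsto q(\alpha z)$ for finitely many nonzero $\alpha\in\operatorname{End}\mathbb G$.

**Theorem A.** *For every correspondence $\Gamma$ on $X$, the following are equivalent.*

1. *$b(n)=e^{o(n)}$.*
2. *$b(n)\asymp n^r$ for an integer $r\ge0$.*
3. *There is a nonconstant morphism $\pi:X\to Y$ such that $(\pi\times\pi)(\Gamma)$ is contained in a model (I), (T) or (M).*

*If these hold and $\Gamma$ is symmetric, then either $\Gamma$ has a first integral or the model can be taken of type (T).*

So intermediate growth never occurs. The translation examples in the appendix of [PS] account for all infinite generic full orbits of subexponential growth.

When the orbits are finite, they are the fibres of a morphism $X\to B$, the *minimal quotient* [PS].

**Theorem B.** *Let $X$ have genus at most $\gamma$. Let $\Gamma$ have finite orbits and both projection degrees at most $d$. There are computable functions $C$ and $C'$ with the following properties.*

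1. *The minimal quotient factors as $X\to X'\to B$, where $\deg(X\to X')\le C(d,\gamma)$ and the Galois closure of $X'\to B$ has genus at most one.*
2. *Suppose $X$ and $\Gamma$ are defined over a field of degree at most $D$ over $\mathbb Q(t_1,\dots,t_k)$, with $k\ge0$ and the $t_i$ independent. Then every orbit has at most $C'(d,\gamma,D)$ points.*

**Corollary C.** *Over an explicitly given finitely generated field of characteristic zero, it is decidable whether a correspondence has a first integral. It is also decidable whether two nonconstant rational functions satisfy $\mathbb C(f)\cap\mathbb C(g)\ne\mathbb C$.*

*Proof.* If the generic orbit is infinite, then $b(n)>n$ for all $n$. So it is finite exactly when $b(C')\le C'$, which can be tested by elimination. For the last statement, take $\Gamma=\{f(x)=f(y)\}\cup\{g(x)=g(y)\}$. ∎

The same test decides finiteness of the orbit of a quadrant walk with large steps whose kernel curve is geometrically irreducible. Apply it to the relation "same $x$ or same $y$" on that curve.

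Sections 2–5 prove Theorem A, and Section 6 proves Theorem B. We use field automorphisms acting on the generic orbit, as Krishnamoorthy does in [Kr].

## 2. The semigroup of a correspondence

The models have polynomial growth because $\mathbb G$ and $\operatorname{End}\mathbb G$ are commutative. Under (3), $b(n)$ is at most $\deg\pi$ times the growth of the model. Thus each of (2) and (3) implies (1). **In Sections 2–5 we assume (1)** and deduce the other assertions.

Let $\Omega$ be an algebraic closure of $\mathbb C(X)$, let $x\in X(\Omega)$ be the tautological point, and put $\mathcal A=\operatorname{Aut}(\Omega/\mathbb C)$. A *generic point* of a curve $Y$ is a point of $Y(\Omega)\setminus Y(\mathbb C)$. The group $\mathcal A$ is transitive on the generic points of each irreducible curve.

The stabilizers $U_y=\operatorname{Gal}(\Omega/\mathbb C(y))$ make $\mathcal A$ a totally disconnected locally compact group. By Galois theory they are exactly its compact open subgroups. Any two are commensurable, so for fixed $y$,

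$$|Ty|\asymp|Tx|\quad\text{uniformly in }T\subset\mathcal A.\tag{2.1}$$

Let $C_g(y)\subset Y\times Y$ be the curve with generic point $(y,gy)$. It determines, and is determined by, the double coset $U_ygU_y$. On the normalization of a correspondence, we write $p_1,p_2$ for the projections and $e_1,e_2$ for their ramification indices. For $C_g(y)$ we have $\deg p_1=|U_ygy|$. The ratio

$$\delta(g)=\frac{\deg p_2}{\deg p_1}=\frac{\operatorname{vol}U_{gy}}{\operatorname{vol}U_y}$$

is a homomorphism independent of $y$. Here vol is a left Haar measure.

Put

$$U=U_x,\qquad S=U\cup\{g:(x,gx)\in\Gamma\},\qquad \mathcal S=\bigcup_nS^n.$$

The set $S$ is compact and open, and $b(n)=|S^nx|$. Every compact subset of $\mathcal S$ lies in some $S^k$.

**Lemma 2.1.** *For each $g\in\mathcal S$ there are a curve $Y$, a generic point $y$ of $Y$, and a morphism $f:Y\to Y$ of degree $\delta(g)$ with $gy=f(y)$.*

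*Proof.* The formula of Willis and Möller ([Wi]; [Mö, Theorem 7.7]) states that

$$\lim_n\,[U:U\cap g^nUg^{-n}]^{1/n}=\min_{U'}\,[U':U'\cap gU'g^{-1}],$$

where $U'$ runs over the compact open subgroups. If $g\in S^k$, the index on the left is $|Ug^nx|\le b(kn)$, so the limit is $1$. Hence $U_y\subset U_{gy}$ for some $y$, that is, $\mathbb C(gy)\subset\mathbb C(y)$. ∎

There are now three cases, treated in Sections 3, 4 and 5:

* some $f$ has degree at least two;
* all $f$ are automorphisms, and one has infinite order;
* all $f$ have finite order.

We first prove two lemmas used in the first two cases.

**Lemma 2.2 (ping-pong).** *Let $\phi,\psi$ be similarities of a metric space. Suppose $\phi$ is a strict contraction fixing a point $o$, and $\psi o\ne o$. For any point $u$ and all large $k$, the $2^j$ words of length $j$ in $\phi^k$ and $\psi\phi^k$ take distinct values at $u$.*

*Proof.* The two maps send an open ball containing $u,o,\psi o$ injectively into disjoint subsets of itself. ∎

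**Lemma 2.3.** *Let $\omega\neq0$ be an invariant differential on $\mathbb G$, and let $z$ be a generic point of $\mathbb G$. Suppose that for every $g\in\mathcal S$, the ratio $p_2^*\omega/p_1^*\omega$ on $C_g(z)$ is a constant $\alpha(g)$. Then (2) and (3) hold with a model (T) or (M). If $\Gamma$ is symmetric, (T) can be used.*

*Proof.* Write $\mathbb G(\mathbb C)=\mathbb C/\Lambda$, and suppose first that $\Lambda\ne0$. The first degree $D_n$ of $C_{g^n}(z)$ is $e^{o(n)}$. Pulling cycles back by $p_1$ and pushing them forward by $p_2$ gives $D_n\alpha(g)^n\Lambda\subset\Lambda$. Thus $\alpha(g)$ lies in the field $\operatorname{End}\mathbb G\otimes\mathbb Q$. It is an algebraic integer, since otherwise $D_n$ would grow exponentially. After an isogeny, we may assume that $\operatorname{End}\mathbb G$ is the maximal order.

So in all cases $\alpha(g)\in\operatorname{End}\mathbb G$. The point $gz-\alpha(g)z$ has zero differential, and therefore

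$$gz=\alpha(g)z+\beta(g),\qquad\beta(g)\in\mathbb G(\mathbb C).$$

The elements of $S$ give a finite set $\Phi$ of affine maps. By (2.1), $b(n)\asymp|\Phi^n|$.

*Suppose some $\alpha_0=\alpha(g_0)$ is not a root of unity.* Move the origin so that $\beta(g_0)=0$. If some $\beta(g)$ is not torsion, then the two affine maps preserve the line it spans in $\mathbb G(\mathbb C)\otimes\mathbb Q$ over $\operatorname{End}\mathbb G\otimes\mathbb Q$. They act on it as $u\mapsto\alpha_0u$ and $u\mapsto\alpha(g)u+1$. The field $\mathbb Q(\alpha_0,\alpha(g))$ has an absolute value with $|\alpha_0|<1$, so Lemma 2.2 contradicts (1).

Hence all $\beta(g)$ are torsion. Replacing $z$ by a multiple, we may assume they vanish. Put $\Sigma=\alpha(U)$. Then $q(z)$ is fixed by $U$, so it equals $\pi(x)$ for a morphism $\pi$. This gives (M). Also $|\Phi^n|\asymp n^r$, where $r$ is the rank of the abelian group generated by $\alpha(S)$.

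If $\Gamma$ is symmetric, then $\alpha_0$ is a unit of infinite order, which forces $\mathbb G=\mathbb G_a$. We then regard the maps $z\mapsto\alpha z$ as translations of $\mathbb G_m$ and use the next case.

*Suppose all $\alpha(g)$ are roots of unity.* They generate a finite group $\Sigma$. The group $U$ acts through a finite group of affine maps, which is cyclic modulo its translations. After moving the origin and replacing $z$ by a multiple, we have $\beta(U)=0$. Again $q(z)=\pi(x)$, and $q(\alpha z+\beta)=q(z+\alpha^{-1}\beta)$. This gives (T).

For the growth, let $T$ be the group generated by the translations in the semigroup generated by $\Phi$. If $\phi^k$ is a translation, then $\phi t\phi^{-1}=(\phi t\phi^{k-1})\phi^{-k}$. So $T$ is normal in the group $\langle\Phi\rangle$. The generators have finite order modulo $T$, so the semigroup maps onto $\langle\Phi\rangle/T$. Hence $T$ is the full translation subgroup, which has finite index. If $r$ is its rank, the semigroup contains $r$ independent translations, and $|\Phi^n|\asymp n^r$. ∎

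## 3. An element of degree at least two

Suppose $g\in\mathcal S$ and $gy=f(y)$ with $\deg f\ge2$. Then $Y$ has genus at most one. Let $\mu$ be the equilibrium measure of $f$. It has continuous local potentials and satisfies $f^*\mu=(\deg f)\mu$.

### 3.1. The measure is preserved

The following argument adapts the ping-pong on heights in [Be].

Consider pairs $(y',\mu')$, where $y'$ is a generic point of a curve and $\mu'$ is a probability measure on that curve with continuous local potentials. For every finite morphism $\theta$, identify $(\theta(y'),\mu')$ with $(y',\theta^*\mu'/\deg\theta)$. Any two classes have representatives with the same $y'$. The formula

$$\operatorname{dist}\bigl((y',\mu'),(y',\mu'+dd^cu)\bigr)=\frac{\max u-\min u}{\operatorname{vol}U_{y'}}$$

is compatible with the identifications and defines a metric.

An element $h\in\mathcal A$ acts by $(y',\mu')\mapsto(hy',\mu')$. This is a similarity of ratio $1/\delta(h)$. Our element $g$ is a strict contraction fixing $(y,\mu)$, and $U$ fixes every pair $(x,\mu')$. By Lemma 2.2 and (1), $\mathcal S$ lies in the stabilizer $G^\mu$ of $(y,\mu)$. This is an open subgroup, and for $h\in G^\mu$,

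$$p_2^*\mu=\delta(h)\,p_1^*\mu\quad\text{on }C_h(y).\tag{3.1}$$

Suppose that $Y$ is elliptic, or that $f$ is conjugate to a power map, a Chebyshev map up to sign, or a Lattès map. Then there is a finite map $\theta:\overline{\mathbb G}\to Y$, with $\mathbb G$ elliptic or $\mathbb G_m$, such that $\theta^*\mu$ is a Haar measure on the maximal compact subgroup.

Choose $z$ with $\theta(z)=y$. By (3.1), in flat coordinates the branches of $C_h(z)$ multiply Lebesgue measure on the plane, or on the real line, by a constant. Their derivatives are therefore constant, and Lemma 2.3 applies.

From now on $Y=\mathbb P^1$ and $f$ is none of these exceptional maps.

### 3.2. Preperiodic curves

Levin's theorem [Le] implies the following for such $f$. Take a disc centred on the Julia set, and a family of holomorphic maps $\sigma$ from the disc to $\mathbb P^1$, each satisfying $\sigma^*\mu=\alpha_\sigma\mu$ with a constant $\alpha_\sigma>0$. If the family is normal and has no constant limit, then it is finite. As in [DFG], this gives:

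$(*)$ *On a disc meeting the Julia set, only finitely many such $\sigma$ have $\alpha_\sigma\in[1/M,M]$.*

To see this, shrink the disc so that its measure is at most $1/2M$. Each $\sigma$ then omits a set of measure at least $1/2$, hence three points at mutual distances bounded below. So the family is normal. If $\sigma_j$ tended to a constant, continuity of the potentials would give $\sigma_j^*\mu\to0$, which is impossible.

**Lemma 3.1.** *For $h\in G^\mu$, the curve $C_h(y)$ is preperiodic under $f\times f$. For each $M$, only finitely many of these curves are periodic with $\delta(h)\in[1/M,M]$.*

*Proof.* Choose a repelling periodic point $a$, of period $k$, over which $p_1$ is unramified. On a small disc about $a$, let $\sigma$ be a branch of $p_2p_1^{-1}$, and let $\phi$ be the branch of $f^{-k}$ fixing $a$. By (3.1) and $(*)$, two of the maps $f^{kj}\sigma\phi^j$ coincide. Their graphs lie in the irreducible curves $(f\times f)^{kj}(C_h(y))$. This proves preperiodicity.

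For the second assertion, fix a repelling periodic point $a$ outside the forward orbits of the critical points. Fix also a disc $D$ about $a$ contracted by the corresponding inverse branch.

Let $C_h(y)$ be periodic. For a suitable $k$, the map $f^k\times f^k$ induces an endomorphism $F$ of its normalization that fixes a point $\zeta\in p_1^{-1}(a)$. If $F^j(\xi)=\zeta$, the identity $p_1F^j=f^{kj}p_1$ gives

$$e_1(\zeta)\,e_{F^j}(\xi)=e_1(\xi).$$

So the local degrees $e_{F^j}(\xi)$ are bounded, and the number of such $\xi$ tends to infinity with $j$. One of them has $e_1(\xi)=1$, and hence $e_1(\zeta)=1$.

The branch $\sigma=p_2p_1^{-1}$ at $\zeta$ is therefore holomorphic at $a$. It commutes with $f^k$, so it extends to $D$. It determines the curve, and $(*)$ finishes the proof. ∎

### 3.3. The iteration model

We have $(f\times f)^n(C_h(y))=C_{g^{-n}hg^n}(y)$. By Lemma 3.1, the group $\delta(G^\mu)$ is discrete in $\mathbb R_{>0}$. Let $\delta(g_0)>1$ generate it, and let $N$ be the kernel of $\delta$ on $G^\mu$.

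The same lemma shows that

$$Q=\{h\in N:C_h(y)\text{ is periodic}\}$$

is compact, and that for each compact $E\subset N$,

$$g^{-n}Eg^n\subset Q\quad\text{for all large }n.\tag{3.2}$$

*Every compact subset $E$ of $N$ generates a relatively compact group.* We may assume $1\in E=E^{-1}$. Put $e=|Qy|$. By (3.2), a conjugate $E_1$ of $E$ satisfies $E_1^e\subset Q$. The increasing sets $E_1^jy$, for $0\le j\le e$, lie in $Qy$, so they stabilize. Thus $\langle E_1\rangle y$ is finite, which proves the claim.

Write $g=g_0^kc$, and $s=g_0^{k(s)}c_s$ for $s\in S$, where $c,c_s\in N$. The integers $k(s)$ are bounded, and they are nonnegative by Lemma 2.1. Choose a compact set $E\subset N$ containing $U_y$, $c$ and all $c_s$.

By (3.2) and the claim, the sets $g^{-n}Eg^n$ with $n\ge0$ generate a compact open subgroup $H$. It satisfies $g^{-1}Hg\subset H$. Since $c\in H$, also $g_0^{-k}Hg_0^k\subset H$. The groups $g_0^{-j}Hg_0^j$ with $0\le j<k$ therefore generate a compact open subgroup $H'$ with $g_0^{-1}H'g_0\subset H'$.

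As $H'$ contains $U_y$ and $U$, Lüroth's theorem shows that its fixed field is $\mathbb C(w)$, with $w=\pi(x)$ for some $\pi:X\to\mathbb P^1$. The element $g_0w$ is fixed by $H'$, so $g_0w=f_0(w)$ for a rational map $f_0$ of degree at least two. Therefore

$$\pi(sx)=f_0^{k(s)}(\pi(x))\qquad(s\in S).$$

This is model (I), and $b(n)\asymp|S^nw|\asymp n$.

A symmetric $\Gamma$ does not occur in this section. In that case $\mathcal S$ is a group on which $\delta\ge1$, so $\delta=1$.

## 4. An automorphism of infinite order

Suppose $\delta=1$ on $\mathcal S$, and some $h\in\mathcal S$ acts on a field $\mathbb C(y)$ with infinite order.

We first arrange that $h^nU_y\subset\mathcal S$. Put $U_j=h^j(U\cap U_y)h^{-j}$ and $P_n=U_0U_1\cdots U_n$. These products are increasing unions of right cosets of $U_0$ in $U_y$, so they stabilize at a set $P$.

We have $hPh^{-1}\subset P$. Both sets are compact and open and have the same measure, so they are equal. Since $U_0P=P$, it follows that $U_jP=P$ for all $j$. Thus $P$ is a compact open subgroup normalized by $h$. For large $n$,

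$$Ph^n=U_0(hU_0)^n\subset\mathcal S.$$

The element $h$ has infinite order on the fixed field of $P$, so that field has genus at most one. After replacing $h$ by a power, we obtain a generic point $z$ of some $\mathbb G$ with $U_z=P$ and

$$hz=z+c,\qquad c\text{ not torsion},\qquad h^nU_z\subset\mathcal S\quad(n\ge1).$$

Fix $g\in\mathcal S$, and let $Z$ be the normalization of $C_g(z)$. The correspondence $Z_n=C_{gh^n}(z)$ is $Z$ with projections $p_1$ and $p_2+nc$.

*Every finite union of the $Z_n$ has subexponential growth.* Indeed, the union $T$ of the corresponding cosets $gh^nU_z$ lies in some $S^k$. The $j$-th images of $z$ form the set $U_zT^jz$, which has size $O(b(kj))$.

**Lemma 4.1.** *Let $\zeta\in Z$, $a=p_1(\zeta)$ and $a'=p_2(\zeta)$.*

1. *$a\in\mathbb G$ if and only if $a'\in\mathbb G$.*
2. *If $a,a'\in\mathbb G$, or if $a=a'\notin\mathbb G$, then $e_1(\zeta)=e_2(\zeta)$.*

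*Proof.* Since $\delta=1$, the transpose of $\Gamma$ has the same growth as $\Gamma$. So the situation is symmetric under $\mathcal S\mapsto\mathcal S^{-1}$, and in each part it suffices to exclude one direction.

(1) Suppose $a\notin\mathbb G$ and $a'\in\mathbb G$. On a finitely generated field of definition, choose an absolute value for which $nc\to a$. For $\mathbb G_a$ the usual one works. For $\mathbb G_m$ one exists because $c$ is not a root of unity. Pass to a complete algebraically closed extension.

Let $t$ be the coordinate $z$ or $1/z$ that vanishes at $a$. The branch at $\zeta$ is a convergent Puiseux series $a'+\kappa t^r+\cdots$, with $\kappa\ne0$ and $r>0$. There is $\epsilon>0$ such that, for all small $t_0\ne0$, a determination of this series is injective on $|t/t_0-1|<\epsilon$. Its values there are at distance $\asymp|t_0|^r$ from $a'$.

Let $D$ be a small disc about $a'$. For large $n$, the translate $D+nc$ lies in such a region, with $t_0\to0$. So translation by $nc$, followed by the branch, is an injection $\psi_n:D\to D$. For $n'\gg n\gg1$, the images of $\psi_n$ and $\psi_{n'}$ are disjoint. Some point therefore has at least $2^{j-1}$ images after $j$ steps of $Z_n\cup Z_{n'}$. No point has more images than a generic point, so this is a contradiction.

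(2) Suppose $e_1>e_2$ at $\zeta$. We first show that a correspondence with such a point over a diagonal point $(a,a)$ has exponential growth. This holds in characteristic zero, and in any characteristic greater than $\deg p_1$.

Take a generic point $z_0$, and extend the valuation at $a$ to the algebraic closure of its field. Choose successive images $z_1,z_2,\dots$ on the branch $\zeta$. A local parameter at $a$, evaluated at $z_j$, has valuation $(e_2/e_1)^j$. So $z_j$ generates a separable extension of the field of $z_0$ with ramification index at least $(e_1/e_2)^j$. Its conjugates give that many distinct $j$-th images of $z_0$.

If $a=a'\notin\mathbb G$, this applies directly to $Z_1$.

If $a,a'\in\mathbb G$, we close the branch by reduction. Choose a finitely generated ring $R\subset\mathbb C$ such that:

* $(\deg p_1)!$ is invertible in $R$;
* the curves have smooth proper models, and $a,a',c\in\mathbb G(R)$;
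* the projections are finite and flat, with indices $e_1,e_2$ at $\zeta$ in every fibre.

By the theorem of Siegel, Mahler and Lang [La], the curve $\mathbb P^1\setminus\{0,1,\infty\}$ and any punctured elliptic curve have finitely many $R$-points. The points $u_n=a'-a+nc$ are distinct. So some $u_n$ with $n\geq1$ reduces to the identity modulo a prime $\mathfrak p$ of $R$. (For $\mathbb G_a$, invert $c$ and use $u_{n+1}/c-u_n/c=1$.)

Modulo $\mathfrak p$, the point $\zeta$ of $Z_n$ lies over $(a,a)$. Hence the reduction of $Z_n$ has exponential growth. By finite flatness, all paths from a point of the reduction lift to paths from a fixed lift of that point. So $Z_n$ has exponential growth, a contradiction. ∎

Now consider the function $p_2^*\omega/p_1^*\omega$ on $Z$. Over $\mathbb G\times\mathbb G$ its order is $e_2-e_1=0$. At the boundary of $\mathbb G_m$, both forms have simple poles. At the boundary of $\mathbb G_a$, its order is $e_1-e_2=0$. So the function is constant, and Lemma 2.3 applies.

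## 5. The periodic case

In the remaining case, every $g\in\mathcal S$ has a positive power in a compact subgroup, and hence in any given open subgroup. Thus $G=\mathcal S$ is a group, and $\delta=1$ on it.

We show that $V=Gx$ is finite. For a nonconstant $t\in\mathbb C(X)$, some symmetric function of the values $t(y)$, $y\in V$, is then a first integral. This gives model (I) with $m=0$ and completes Theorem A.

Since $S^{-1}\subset S^k$ for some $k$, we may symmetrize $\Gamma$ and remove the diagonal. Then $V$ is a connected $d$-regular graph on which $G$ is transitive. **Suppose that $V$ is infinite.** We shall remove the ramification of $\Gamma$ and then obtain a contradiction by uniformization.

First,

$$\log b(n)/\log n\to\infty.\tag{5.1}$$

Otherwise $b(n)\le n^D$ for some $D$ and arbitrarily large $n$. By Trofimov's theorem in the form [TT, Corollary 2.4], $V$ then has a quotient with finite fibres on which $G$ acts through a finitely generated virtually nilpotent group with finite stabilizers. That group is torsion, hence finite. So $V$ would be finite.

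### 5.1. Local structure

Make $X(\mathbb C)$ a graph whose directed edges are the points $\zeta$ of the normalization of $\Gamma$. Its components are the orbits. Let $\mathcal R$ be the finite set of endpoints of edges with $(e_1,e_2)\ne(1,1)$.

Let $L=\mathbb C(V)$, a Galois extension of $\mathbb C(x)$. Let $\bar G$ and $\bar U$ be the images of $G$ and $U$ in $\operatorname{Aut}L$. A place $v$ of $L/\mathbb C$ gives a reduction map $y\mapsto\bar y$ from $V$ onto an orbit $O$. An edge $\zeta$ starting at $\bar y$ has exactly $e_1(\zeta)$ lifts starting at $y$.

Let $H_v$ be the stabilizer of $v$ in $\bar G$. Let $\nu(a)$ be the ramification index of $L/\mathbb C(x)$ at $a\in X(\mathbb C)$.

**Lemma 5.1.**

1. *The function $\nu$ is finite and bounded. Along an edge from $a$ to $a'$, we have $\nu(a)/e_1=\nu(a')/e_2$.*
2. *The group $H_v$ embeds in the group of roots of unity, and $O=H_v\backslash V$. The stabilizer of $y$ in $H_v$ has order $\nu(\bar y)$.*
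3. *Every orbit $O$ is infinite.*

*Proof.* The Galois group of $L/\mathbb C(y)$ is transitive on the extensions of a place. Hence two vertices have the same reduction exactly when they lie in the same $H_v$-orbit.

Let $\nu_0(y)\in\mathbb Q_{>0}$ be the valuation of a local parameter at $\bar y$, evaluated at $y$. Normalize so that $\nu_0(x)=1$. An element of $H_v$ multiplies the valuation by a constant. This constant is $1$, because a power of the element fixes $x$. So $\nu_0$ descends to $O$.

Along edges we have $\nu_0(a)/e_1=\nu_0(a')/e_2$. Only finitely many edges change its value, so $\nu_0$ takes finitely many values.

Let $t$ be a local parameter at $\bar x$, and let $M$ be a common denominator of the numbers $\nu_0(a)/e_1$. If $y$ is defined over $\mathbb C((t^{1/M}))$, then so are the required $e_1$-th roots of its local parameter, and hence so are its neighbours. Thus $v$ is discrete, and $\nu$ is proportional to $\nu_0$ on $O$. On orbits missing $\mathcal R$ we have $\nu=1$. This proves (1).

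The group $H_v$ acts faithfully on the completion $\mathbb C((u))$ of $L$. The stabilizer of $y$ is an inertia group, of order $\nu(\bar y)$. Each element of $H_v$ has a power in this stabilizer, so $H_v$ is torsion. A formal diffeomorphism of finite order with linear part $1$ is the identity. This proves (2).

If $O$ were finite, $H_v$ would act on the connected graph $V$ with finitely many orbits and finite stabilizers. It would be finitely generated, hence finite, and $V$ would be finite. ∎

A path avoiding $\mathcal R$ defines a germ of biholomorphism. By the lemma, the germ of a closed path has finite order. It is therefore determined by its *multiplier*, a root of unity. A lift of the path to $V$ is closed exactly when the multiplier is $1$.

### 5.2. There are few almost invariant sets

Write $e(A,A')$ for the number of edges from $A$ to $A'$, and put $e(A)=e(A,A^c)$. Given $s$, let $n$ be minimal with $b(n)\ge8s$. By (5.1), $n=s^{o(1)}$.

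Call a nonempty set $A\subset X(\mathbb C)\setminus\mathcal R$ a *trap* if $|A|\le s$ and $e(A)\le|A|/2n$.

**Lemma 5.2.** *The number of pairwise disjoint traps is at most a constant $k_0$ depending only on $X$.*

*Proof.* Put $b=b(n)$. For each $a\in X(\mathbb C)$, fix a place with $\bar x=a$. For $a$ in a trap $A$, let $V_a\subset S^nx$ be the set of endpoints of lifts, starting at $x$, of paths in $A$ from $a$ of length at most $n$. We claim that

$$\sum_{a\in A}(b-|V_a|)\le n\,b\,e(A).\tag{5.2}$$

This is a version of the averaging argument of Coulhon and Saloff-Coste. Give each $y\in S^nx$ weight $1$, shared equally among the geodesics from $x$ to $y$. Each $U$-orbit of geodesics $(x_0,x_1,\dots)$ consists of the generic points over $x$ of a smooth curve $W$. The geodesics in it have a common weight $w_W$. Since $\delta=1$, all the maps $x_j:W\to X$ have the same degree $D_W$. Also $\sum_Ww_WD_W=b$.

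At the place chosen for $a$, exactly $e_{x_0}(\xi)$ geodesics reduce to a given point $\xi\in W$ over $a$. Suppose such a geodesic ends outside $V_a$. Then its reduction leaves $A$ for the first time at a vertex $x_j(\xi)\in A$, with $j<n$. The preceding edges are unramified, so $e_{x_0}(\xi)=e_{x_j}(\xi)$. There are at most $e(A)$ possible values of $x_j(\xi)$. Thus each pair $(W,j)$ contributes weight at most $w_WD_We(A)$. This proves (5.2).

It follows that $\sum_a|V_a|\ge|A|b/2$. Apply Cauchy–Schwarz over the $|A|^2$ possible pairs $(a,\bar y)$. There are at least $b^2/4$ triples $(a,y,y')$ with $y,y'\in V_a$ and $\bar y=\bar y'$. At most $sb\le b^2/8$ of them have $y=y'$. So each trap gives at least $b^2/8$ triples with $y\ne y'$.

Let $W'$ be the smooth, possibly disconnected, curve parametrizing the triples $(x,y,y')$ with $y\ne y'$ in $S^nx$. Its degree over $X$ is less than $b^2$. Our triples reduce to points of $W'$ where the maps $y$ and $y'$ agree. These points are unramified over $X$, so distinct triples give distinct points.

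Embed $X$ in projective space with degree $d_X$. Two distinct maps of degree $D$ from a curve to $X$ agree at no more than $2d_XD$ points, because some $y_iy'_j-y_jy'_i$ is a nonzero section of a line bundle of that degree. So the total number of our triples is at most $2d_Xb^2$. We may take $k_0=16d_X$. ∎

### 5.3. Isoperimetry in every orbit

**Proposition 5.3.** *For every orbit $O$ there is $c>0$ such that $e(A)\ge c|A|^{3/4}$ for all finite $A\subset O$.*

*Proof.* Choose a finitely generated field $K$ over which $X$, $\Gamma$ and one point of $O$ are defined. Then $\operatorname{Gal}(\bar K/K)$ acts on the graph $O$ and permutes its traps. Implied constants below may depend on these data.

Suppose the inequality fails. Since $O$ is infinite and connected, there are sets $A_0\subset O\setminus\mathcal R$ of size $s\to\infty$ with $e(A_0)\le s^{3/4}$. Choose a nonempty $A\subset A_0$ minimizing $\eta=e(A)/|A|$. We may take $A$ connected. For large $s$,

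$$\eta\le s^{-1/4}\le 1/(4n).$$

*Step 1: $A$ has small diameter.* For $P\subset A$, minimality applied to $A\setminus P$ gives

$$e(P)\le\eta|P|+2e(P,A\setminus P).$$

Let $P_i$ be the balls about a point of $A$ in the intrinsic metric of $A$. Since $|A|\le s$, some $i=O(n\log s)$ satisfies $|P_{i+1}|\le(1+\frac1{8dn})|P_i|$. Then $e(P_i,A\setminus P_i)\le|P_i|/8n$, so $P_i$ is a trap. By Lemma 5.2, $A$ has intrinsic diameter $O(n\log s)=s^{o(1)}$.

The Galois conjugates of $A$ are traps. A maximal disjoint family of them has at most $k_0$ members, and every conjugate meets one of these. So the union of all conjugates has at most $k_0$ components, each of intrinsic diameter at most some $\rho=s^{o(1)}$, with $\rho\geq2$. Let $T$ be the component containing $A$. It is stable under a Galois subgroup $\mathcal G$ of index at most $k_0$.

*Step 2: every multiplier in $T$ comes from a short loop.* Let $E$ be the set of multipliers of closed paths in $T$ of length at most $2\rho+1$. It is $\mathcal G$-stable and has size $e^{O(\rho)}$. It generates the group of all multipliers of closed paths in $T$, which is therefore cyclic of some finite order $m$.

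The cyclotomic character maps $\mathcal G$ onto a subgroup of $\hat{\mathbb Z}^\times$ of bounded index $k$. If $\zeta\in E$ has order $j$, then $\varphi(j)\le k|E|$, so $\log j=O(\rho)$. Choose a prime $\ell=O(\rho)$ not dividing $j$. All the powers $\zeta^{\ell^{ki}}$ lie in $E$. Expanding exponents in base $\ell^k$ shows that every power of $\zeta$ is a product of $\rho^{O(1)}$ elements of $E$.

Next we bound the number of primes $p$ dividing $m$. Each divides the order of an element of $E$, so $p\le e^{O(\rho)}$. Every path in $O$, and hence every multiplier, is defined over a tower of extensions of $K$ of degrees at most $d$. So $[K(\zeta_p):K]$ has no prime factor greater than $d$.

The integer $p-1$ divides $[K(\zeta_p):K]\,[K\cap\overline{\mathbb Q}:\mathbb Q]$. Its prime factors therefore lie in a fixed finite set. There are only $\rho^{O(1)}$ such integers below $e^{O(\rho)}$.

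Thus $\rho^{O(1)}$ elements of $E$ generate the multiplier group, one for each prime dividing $m$. Every multiplier is consequently realized by a loop of length $\rho^{O(1)}$, at any base point of $T$.

*Step 3: lift to $V$.* Lifting paths in $T$ from one vertex gives an $m$-sheeted cover $\tilde T\subset V$. By Step 2, it has diameter $\rho^{O(1)}$. The preimage $\tilde A\subset\tilde T$ of $A$ has $m|A|$ vertices and at most $m\,e(A)$ outgoing edges.

By the inequality of Babai and Szegedy [BS], recalled in [DM], a finite set $F$ in an infinite connected locally finite vertex-transitive graph has at least $|F|/(\operatorname{diam}F+1)$ outside neighbours. Hence

$$s^{-1/4}\ge\eta\ge\rho^{-O(1)}=s^{-o(1)},$$

a contradiction. ∎

**Corollary 5.4.** *On each orbit $O$, the function $\nu$ equals a constant $\nu_O$ outside a finite set.*

*Proof.* Simple random walk on $V$ projects to a Markov chain $(a_n)$ on $O$, which takes an edge with probability $e_1/d$. By Lemma 5.1(1), this chain is reversible, with conductances $e_1/\nu(a)$ bounded above and below.

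By Varopoulos's theorem [Wo, §14], the four-dimensional isoperimetric inequality of Proposition 5.3 implies that the $n$-step transition probabilities are uniformly $O(n^{-2})$. So the chain almost surely visits $\mathcal R$ finitely often. The probability that it ever visits $\mathcal R$ tends to zero as the starting point goes to infinity. Therefore

$$u(a)=\mathbb E_a\lim_n\nu(a_n)$$

is a bounded harmonic function, and $u-\nu\to0$ at infinity.

Bounded harmonic functions on $V$ are constant, by Avez's entropy argument, which we recall. The entropy $h_n$ of the $n$-step distribution is at most $\log b(n)$, so $\liminf(h_{n+1}-h_n)=0$. This difference is the mean, over neighbours $y$ of $x$, of the relative entropy of the $n$-step distribution from $y$ with respect to the $(n+1)$-step distribution from $x$. By Pinsker's inequality, a bounded harmonic function takes the same value at $x$ and $y$.

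So $u$ is constant. Since $\nu$ is integer-valued, the corollary follows. ∎

### 5.4. Removing the ramification

The next lemma is a form of Dietzmann's lemma. It will be used again in Section 6.

**Lemma 5.5.** *Let $\mathcal T$ be a set of automorphisms of a connected graph of degree at most $d$, stable under conjugation by its own elements. Suppose each $\tau\in\mathcal T$ satisfies $\tau^e=1$ and moves every vertex by at most $r$. Then the orbits of $\langle\mathcal T\rangle$ have size bounded by a computable function of $d,e,r$.*

*Proof.* Write $y=\tau_k\cdots\tau_1x$ with $k$ minimal. The $\tau_i$ have boundedly many restrictions to the ball of radius $er$ about $x$. If $k$ is large, then $e$ of them have the same restriction. Using $\tau\tau'=(\tau\tau'\tau^{-1})\tau$, move these factors to the right end without changing them or the length of the word. Their product fixes $x$, contrary to minimality. So $k$ is bounded. ∎

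For a place $v$ with orbit $O$, let $I_v\subset H_v$ be the subgroup of order $\nu_O$. By Lemma 5.1(2), it is the stabilizer of every $y$ with $\nu(\bar y)=\nu_O$.

Only finitely many orbits meet $\mathcal R$. By Corollary 5.4, every vertex is therefore within bounded distance of a vertex fixed by $I_v$, uniformly in $v$. So Lemma 5.5 applies to $\bigcup_vI_v$. The closed normal subgroup $N\subset\bar G$ generated by the $I_v$ thus has finite orbits.

Put $L'=L^N$ and $F=L^{\bar UN}$. Then $\mathbb C(x)/F$ is finite and $L'/F$ is Galois. Over all but finitely many places of $F$, the inertia group of $L/F$ at $v$ is $I_v\subset N$. So $L'/F$ is ramified at finitely many places, with finite indices.

Choose a finite subextension $\mathbb C(y)/F$ over which $L'$ is unramified, and let $Y$ be its curve. Then $U_y\subset G$. Since $L'$ is $G$-stable, the normalization of every $C_g(y)$, for $g\in G$, is étale over both factors.

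Uniformize $Y=\Pi\backslash\tilde Y$. The group $G$ is generated by $U_y$ and finitely many elements $g_i$. Each $C_{g_i}(y)$ is the image of the graph of some $\lambda_i\in\operatorname{Aut}\tilde Y$ commensurating $\Pi$. Let $\Lambda$ be generated by $\Pi$ and the $\lambda_i$. Composing correspondences shows that the curves $C_g(y)$, for $g\in G$, are exactly the images of the graphs of elements of $\Lambda$.

Each $\lambda\in\Lambda$ acts on the maximal unramified extension of $\mathbb C(y)$. An extension $g$ of this automorphism to $\Omega$ has $C_g(y)$ among these curves, so $g\in G$. A power of $g$ fixes $y$. Hence **every element of $\Lambda$ has a positive power in $\Pi$.** This forces $[\Lambda:\Pi]<\infty$, as follows.

* In genus $0$, $\Lambda$ is a finitely generated torsion linear group. It is finite by Schur's theorem.
* In genus $1$, the linear parts of $\Lambda$ form a finite group. Its translation subgroup is finitely generated and is torsion modulo $\Pi$.
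* In genus at least $2$, Selberg's lemma gives a torsion-free subgroup of finite index in $\Lambda$. Its nontrivial elements have nontrivial powers in $\Pi$, so they are hyperbolic. A nonelementary subgroup of $\mathrm{PSL}_2(\mathbb R)$ without elliptic elements is discrete [Bd, §8.3]. Thus $\Lambda$ is discrete and contains the cocompact lattice $\Pi$.

There are therefore finitely many curves $C_g(y)$. So $Gy$ is finite, and by (2.1) so is $V$. This contradiction proves Theorem A. ∎

## 6. Proof of Theorem B

In this section, "bounded" and "large" refer to computable functions of $d$ and $\gamma$, and in §6.2 also of $D$.

Symmetrize $\Gamma$, remove the diagonal, and let $d$ now denote the resulting degree. The generic orbit $V$ is a finite connected vertex-transitive graph. If $|V|$ is bounded, take $X'=B$. So we may assume that $|V|$ is large.

Put $L=\mathbb C(V)$ and $G=\operatorname{Gal}(L/\mathbb C(B))$, and let $U$ be the stabilizer of $x$. By the Castelnuovo–Severi inequality, the components of $\Gamma$ have bounded genus. So the projections have at most $R$ ramification points, with $R$ bounded.

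### 6.1. The factorization

It suffices to find a normal subgroup $N\subset G$ with bounded orbits such that $L^N$ has genus at most one. We then take $\mathbb C(X')=L^{UN}$.

Put $k=100Rd^R$. We use the main theorem of DeVos and Mohar [DM], applied to the components of a set. Since $\operatorname{diam}V\ge31(k+1)^2$, it gives one of two alternatives.

* **(a)** $\operatorname{Aut}V$ preserves a partition of $V$ into blocks of size at most $k/2$, arranged in a circuit. Every edge joins blocks at distance at most $k/2$ along the circuit.
* **(b)** Every set of size at most $|V|/2$ with at most $k$ outgoing edges has size at most $k(2k^3+k^2)$.

*Case (a).* Let $N$ be the kernel of the action on the blocks. Its orbits are bounded, and $G/N$ is a large subgroup of a dihedral group. Some edge joins two distinct blocks, and these are not antipodal. The pointwise stabilizer of this edge therefore lies in $N$. So $L^N$ embeds in the function field of a component of $\Gamma$ and has bounded genus. As $|G/N|$ is large, Hurwitz's automorphism bound shows that this genus is at most one.

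*Case (b).* For $a\in B$, let $\sigma_a\in G$ generate an inertia group, and let $o_a$ be its order. Let $\ell_a(y)$ be the length of its cycle through $y\in V$. Its cycles on vertices correspond to the points of $X$ over $a$. Its cycles on directed edges correspond to the points over $a$ of the normalization of $\Gamma$. At an edge $(y,y')$,

$$e_1=\frac{\operatorname{lcm}(\ell_a(y),\ell_a(y'))}{\ell_a(y)}\le d.$$

Summed over all $a$, at most $R$ cycles of edges have $\ell_a(y)\ne\ell_a(y')$. Thus $\ell_a$ is nonconstant for at most $R$ points $a$, and it takes at most $R+1$ values. Adjoining these values one at a time, using connectedness, gives $o_a\le d^R\min\ell_a$.

If $o_a>100d^R$, all cycles have length greater than $100$. In that case put $m_a=o_a$.

Otherwise, $\ell_a$ changes value along at most $k$ edges. By (b), it has a single value $m_a$ outside a set of bounded size $C_1$.

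In both cases $\sigma_a^{m_a}$ moves at most $C_1$ vertices. Put $m'_a=\min(m_a,100)$. The number of cycles of $\sigma_a$ is at most $|V|/m'_a+C_1$, and the term $C_1$ is needed for at most $R$ points. The Riemann–Hurwitz formula for $X\to B$ gives

$$2g_B-2+\sum_a\Bigl(1-\frac1{m'_a}\Bigr)\le\frac{2\gamma+RC_1}{|V|}<\frac1{42}.$$

A positive value of the left side is at least $1/42$, so the left side is nonpositive. An entry $100$ can then occur only if $g_B=0$ and either at most two entries exceed $1$, or the entries exceeding $1$ are $(2,2,100)$. Hence also

$$2g_B-2+\sum_a\Bigl(1-\frac1{m_a}\Bigr)\le0.\tag{6.1}$$

Let $N$ be generated by all elements of $G$ that move at most $C_1$ vertices. These elements have order dividing $C_1!$ and displacement at most $2C_1$. By Lemma 5.5, $N$ has bounded orbits. The Galois extension $L^N/\mathbb C(B)$ has ramification indices dividing the $m_a$. By (6.1), $L^N$ has genus at most one. This proves part (1).

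### 6.2. The arithmetic bound

Let $K$ be the field of definition, and work over $\bar K$. Enlarge $N$ to the kernel of the action of $G$ on the set of $N$-orbits. Then $G/N$ acts faithfully on the quotient graph $V'$, which has bounded degree. It also acts faithfully on the curve $Y$ with function field $L^N$, which has genus at most one. We must bound $|G/N|$, and we may assume it exceeds $60$.

The group $U^{\mathrm{ar}}=\operatorname{Gal}(\bar K(V)/K(x))$ maps onto $\operatorname{Gal}(\bar K/K)$. It acts on the graph $V$, fixes $x$, and normalizes $G$. By the construction of $N$, in either case, it normalizes $N$. So it acts semilinearly on $Y$.

Let $T\subset G/N$ be the translation subgroup if $Y$ has genus one. If $Y$ has genus zero, $G/N$ is cyclic or dihedral, and we let $T$ be its rotation subgroup. In both cases $T$ is abelian, has index at most $6$, and is normalized by $U^{\mathrm{ar}}$.

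The ball of radius $5$ about the base vertex of $V'$ meets every $T$-orbit. So $T$ is generated by the set $T_0$ of its elements that move the base vertex by at most $11$. Since $T$ is abelian, an element of $T$ is determined by its restriction to this ball. Hence $T_0$ has bounded size. It is stable under $U^{\mathrm{ar}}$. It remains to bound the orders of its elements.

*Genus zero.* An element of $T_0$ has multipliers $\zeta^{\pm1}$. Conjugation by $U^{\mathrm{ar}}$ acts on $\zeta+\zeta^{-1}$ through $\operatorname{Gal}(\bar K/K)$. So $\zeta$ has bounded degree over $K$, and hence bounded order.

*Genus one.* The $j$-invariant of $Y$ lies in $K$. Identify the Jacobian of $Y$ with $E_{\bar K}$ for an elliptic curve $E/K$. Conjugation by $U^{\mathrm{ar}}$ agrees with the Galois action on $E(\bar K)$ up to $\operatorname{Aut}(E_{\bar K},0)$, a group of order at most $6$. So the elements of $T_0$ are torsion points of bounded degree over $K$.

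Merel's theorem [Me], made effective by Parent [Pa], bounds the order of a torsion point on an elliptic curve over a number field in terms of the degree of that field. If $K$ is not a number field, first specialize $t_1,\dots,t_k$ to rational values with good reduction. This preserves the order of the point and does not increase the degree.

Thus $|T|$ is bounded, and so is $|V|\le6|T|\,|Nx|$. ∎
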